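\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{{\bf Large volume limits of unitary conformal field theories
and the Einstein equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rema}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\it Proof.}\hspace{2ex}}
\newcommand{\epfv}{\hspace*{\fill}\rule{1ex}{1.4ex}\vspace{1em}}
\newcommand{\ep}{\varepsilon}
\newcommand{\se}{\sqrt{\varepsilon}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bL}{\bar{L}}
\newcommand{\bJ}{\bar{J}}
\newcommand{\bd}{\bar{\delta}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bra}{\langle}
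\newcommand{\ket}{\rangle}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\res}{\mathrm{Res}}

\begin{document}
\maketitle

\begin{abstract}
Consider a sequence of unitary conformal field theories whose states of
conformal dimension of order $\ep\to 0$ converge to the functions on a
closed $N$-dimensional Riemannian manifold $X$, and whose central charges
$c$ tend to $N$. We show that $X$ satisfies the Einstein equations of
string theory, with a dilaton, a closed three-form and a nonnegative
matter term, and that $(N-c)/\ep$ tends to three times the lowest
eigenvalue of a Schr\"odinger operator of Perelman type on $X$. In
particular, $X$ is Ricci flat if and only if $c=N+o(\ep)$. For smooth
limits, this proves the prediction of Kontsevich and Soibelman that the
target space of a degenerating family with $c=\dim X$ is Ricci flat.
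Only the leading order of the limit is assumed. No Lagrangian or
supersymmetry is used.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This paper is concerned with the space-time geometry determined by the
world-sheet structure of conformal field theories. We show that when a
sequence of unitary theories converges to a smooth target space whose
dimension is the limit of the central charges, the axioms of the theories
force the Einstein equations on that space.

In \cite{H}, Huang constructed genus-zero conformal field theories on
completions of vertex operator algebras and recognized these completions,
up to weak homotopy, as double loop spaces. He asked what finer
topological and geometric properties of space-time can be recognized from
theories which are given without any geometry. Physics suggests an answer.
Friedan \cite{F} and Callan, Friedan, Martinec and Perry \cite{CFMP} found
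that a nonlinear sigma model is conformally invariant at one loop
when its target satisfies the Einstein equations. (See \cite{BNS}
for a derivation using operator product expansions and \cite{N}, \cite{GW}
for mathematical treatments of the perturbation theory.) These works start
from a Lagrangian with a given target.

Kontsevich and Soibelman \cite{KS} proposed to start instead from abstract
unitary theories (see also \cite{FG}). In a family whose spectral gap
$\ep$ tends to $0$, the states of small dimension should form the algebra
of functions on a space $X$, and $\ep^{-1}(L(0)+\bL(0))$ should become a
Laplacian. They predicted that $X$ is Ricci flat when the central charge
equals $\dim X$ (\cite{KS}, Section 2.2). Roggenkamp and Wendland
\cite{RW} defined limits of this kind and worked out tori and the minimal
models. Soibelman \cite{S} discusses the expectation, going back to
\cite{KS} and to lectures of Kontsevich, that unitarity makes the
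Bakry-\'Emery Ricci curvature of $X$ nonnegative. Ooguri and Wang \cite{OW}
argued that the limit contains at most $c$ free bosons. These are
statements about the leading order, at which Ricci flatness cannot be
seen. Indeed, the $SU(2)$ Wess-Zumino-Witten models converge to the round
three-sphere, and their central charges tend to $3$. What matters is the
rate at which $c$ approaches $\dim X$.

We compute this rate. Let $(X,g)$ be the limit, $N=\dim X$, and let
$d\mu=e^{-\Phi}d\mathrm{vol}$ be the probability measure given by the
vacuum. Assume that the central charges $c_n$ tend to $N$. Our main result
(Theorem \ref{main}) gives a closed three-form $H$ and a symmetric
tensor $\tau\ge 0$ such that $d^{*}(e^{-\Phi}H)=0$ and
\begin{eqnarray}
\Ric+\nabla^{2}\Phi&=&\tfrac14H^{2}+\tau,\label{einstein}\\
R+2\Delta\Phi-|\nabla\Phi|^{2}-\tfrac1{12}|H|^{2}
&=&\lim\frac{N-c_n}{3\ep_n}.\label{dilaton}
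\end{eqnarray}
Here $R$ is the scalar curvature, $H^2_{ij}=H_{ikl}H_{j}{}^{kl}$ and
$|H|^2=\tr H^2$. For $\tau=0$ these are the equations of \cite{CFMP}. The
tensor $\tau$ comes from marginal fields oscillating at the string scale,
and it vanishes under one further smoothness condition. It follows that
$X$ is Ricci flat if and only if $c_n=N+o(\ep_n)$, and that otherwise $X$
carries a metric of positive scalar curvature. We know of no earlier
derivation of (\ref{dilaton}), or of Ricci flatness without supersymmetry,
from the axioms.

The proof has two main steps. First, the rescaled derivatives of the light
fields satisfy the Jacobi identity for vertex algebras up to an error of
order $\ep$, and we compute this error. As in \cite{C}, the
four-point functions are controlled by their singularities. Second, we show
that the stress tensor agrees with a quadratic expression in these
derivatives up to $o(\se)$. This rests on the coset construction
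\cite{GKO} and on the triviality of unitary positive energy Virasoro
modules of central charge $0$ \cite{G}. Comparing the norms of the two
vectors gives (\ref{dilaton}).

The leading-order picture of \cite{KS} is our hypothesis (Definition
\ref{limit}). We do not prove that every degenerating family has such a
limit, we do not treat singular $X$, and we do not construct theories with
a prescribed target.

The sections are arranged as follows. Section 1 defines large volume
limits. In Section 2 we construct the currents acting in the limit, and in
Section 3 the tensors $H$ and $\tau$. The corrected Jacobi identity is
proved in Section 4, and the stress tensor is approximated in Section 5.
The main theorem, its consequences and examples are given in Section 6.

\section{Unitary conformal field theories and their large volume limits}

In this section, we state our hypotheses and compute some three-point
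functions. Only genus-zero axioms are needed. They are the usual
ones for unitary full field algebras (see \cite{HK}, \cite{AMT}).

A {\it unitary conformal field theory of central charge $c$} is an inner
product space $F=\coprod F_{h,\bar h}$, where $h,\bar h\ge0$ and the
{\it spin} $h-\bar h$ is an integer, with the following structure. Inner
products are antilinear in the first variable. We call $h+\bar h$ the
{\it energy}, and the spaces of bounded energy are finite-dimensional.

\begin{enumerate}
\item[(F1)] There are commuting unitary representations $L(m)$, $\bL(m)$ of
the Virasoro algebra of central charge $c$, with $L(0)=h$ and
$\bL(0)=\bar h$ on $F_{h,\bar h}$, and a unit vector $\one\in F_{0,0}$.

\item[(F2)] For $z\in\mathbb{C}^{\times}$ there are vertex operators
$Y(u,z):F\to\prod F_{h,\bar h}$, linear in $u$, with $Y(\one,z)=1$,
$Y(L(-1)u,z)=\partial_zY(u,z)$ and
$$[L(m),Y(u,z)]=\sum_{j\ge-1}\binom{m+1}{j+1}z^{m-j}Y(L(j)u,z),$$
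and similarly for $\bL(m)$ and $\bar z$. They satisfy the skew-symmetry
$Y(u,z)v=e^{zL(-1)+\bar z\bL(-1)}Y(v,-z)u$.

\item[(F3)] There are real analytic functions
$\bra\nu,\mathbf{m}(u_3,z_3;u_2,z_2;u_1,z_1)\ket$ of distinct points $z_i$,
symmetric in the pairs $(u_i,z_i)$. Whenever
$|z_3-w|>|z_2-w|>|z_1-w|$, they equal the absolutely convergent series
$$\bra\nu,e^{wL(-1)+\bar w\bL(-1)}Y(u_3,z_3-w)Y(u_2,z_2-w)
Y(u_1,z_1-w)\one\ket.$$

\item[(F4)] There is an antiunitary involution $\theta$ commuting with
$L(m)$ and $\bL(m)$, with $\theta Y(u,1)v=Y(\theta u,1)\theta v$. If $a$ is
a primary vector of spin $0$ which is {\it real}, that is, fixed by
$\theta$, then $Y(a,1)$ is Hermitian.
\end{enumerate}

For integers $p,q$, let $\Pi_{p,q}$ be the projection onto the
{\it window} $F^{p,q}$, where $h-p$ and $\bar h-q$ lie in
$[-\frac12,\frac12)$. There $h-p=\bar h-q$. For $u\in F^{p,0}$ and
$v\in F^{p',0}$ put
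$$u_{(k)}v=\Pi_{p+p'-k-1,0}\,Y(u,1)v.$$
Elements $a,b,x$ of $F^{0,0}$ are primary of spin $0$. We write
$ab=a_{(-1)}b$, and $x\cdot v=x_{(-1)}v$ for $v\in F^{1,0}$. For real
vectors, $\bra x,ab\ket$ is real and totally symmetric. Given $\ep>0$, put
$\cL=\ep^{-1}(L(0)+\bL(0)-p-q)$ on $F^{p,q}$, and
$$\delta=\frac{i}{\se}L(-1),\qquad \bd=\frac{i}{\se}\bL(-1),\qquad
K_a=\bd\delta a.$$
Finally let
\begin{eqnarray*}
2\Gamma(a,b)&=&(\cL a)b+a(\cL b)-\cL(ab),\\
2\Gamma_2(a,b)&=&\Gamma(\cL a,b)+\Gamma(a,\cL b)-\cL\Gamma(a,b),\\
\Theta(a,b)&=&\Gamma_2(a,b)-\Gamma(\cL a,b)-\Gamma(a,\cL b)+(\cL a)(\cL b).
\end{eqnarray*}

Now let $F_n$ be a sequence of theories with bounded central charges $c_n$,
and let $\ep_n\to0$. To avoid passing to subsequences, we take all limits
along a fixed free ultrafilter, and we usually omit $n$. A {\it state} is a
sequence $\psi_n\in F_n$ of bounded norm and bounded energy. A vector space
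of states is {\it stable} if it is closed under $\theta$ and under
$\phi_n(L(0),\bL(0))$ for all uniformly bounded sequences of functions
$\phi_n$.

\begin{defn}\label{limit}
{\rm Let $(X,g)$ be a closed connected Riemannian manifold and let
$d\mu=e^{-\Phi}d\mathrm{vol}$ be a probability measure with $\Phi$ smooth.
We call $(X,g,\Phi)$ a {\it large volume limit} of $(F_n,\ep_n)$ if there
are stable spaces of states $\cS_0,\cS_1\subset\cT$ with the following
properties.
\begin{enumerate}
\item[(L1)] {\it Smoothness.} The states in $\cS_p$ lie in the windows
$F^{p,0}_n$. We have $\one\in\cS_0$, $\cL\cS_p\subset\cS_p$,
$\delta\cS_0\subset\cS_1$, and $\Pi_{p,0}Y(u,1)v\in\cS_p$ for
$u,v\in\cS_0\cup\cS_1$ and $p=0,1$.

\item[(L2)] {\it Geometry.} There is a linear map from $\cS_0$ onto a dense
unital subalgebra $\cA$ of $C^\infty(X)$. It takes products to products,
$\theta$ to conjugation, $\cL$ to $-\Delta+\nabla\Phi\cdot\nabla$ and
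$\lim\bra\cdot,\cdot\ket$ to the inner product of $L^2(\mu)$. Moreover
$g=\sum\omega_i\otimes\omega_i$ for finitely many real one-forms $\omega_i$
in $\Omega=\cA\,d\cA$. (This is automatic if $\cA=C^\infty(X)$.)

\item[(L3)] {\it Convergence.} Let $u,v$ range over the states $a$,
$\delta a$, $\bd a$, $K_a$ with $a\in\cS_0$. The space $\cT$ is closed under
$L(m)$, $\bL(m)$ and $\Pi_{p,q}Y(u,1)$, and contains every state obtained by
multiplying one of its elements by a sequence of scalars. For
$\nu,\psi\in\cT$, the functions
$\bra\nu,\mathbf{m}(u,z;v,1;\psi,0)\ket$ and their derivatives are bounded,
uniformly in $n$, on compact subsets of $\mathbb{C}\setminus\{0,1\}$.

\item[(L4)] {\it Leading terms.} Let $\cW$ be the quotient of $\cT$ by the
states whose norms tend to $0$. The limits of the operators $Y(a,1)$ make
$\cW$ an $\cA$-module, and
$$\lim_{z\to1}\,(z-1)^2\lim_n\,
\bra\nu,\mathbf{m}(\delta a,z;\delta b,1;\psi,0)\ket
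=\bra\nu,(\nabla a\cdot\nabla b)\psi\ket.$$
The same holds with $\bd$ and $\bar z-1$.
\end{enumerate}}
\end{defn}

For a general manifold one has in mind that $\cT$ consists of all states,
and $\cS_p$ of all states in $F^{p,0}$ on which every power of $\cL$ is
bounded. Smaller spaces are convenient in examples. No rate of convergence
is assumed, and no condition is imposed on the curvature.

From now on we fix such a limit. The letters $a,b,a',b',x,y$ denote real
elements of $\cS_0$ and also their images in $\cA$. We identify vectors and
covectors by $g$, and $\int$ means $\int_X\,\cdot\;d\mu$. Bochner's formula
gives
$$\Gamma(a,b)\to\nabla a\cdot\nabla b,\qquad
\Gamma_2(a,b)\to\nabla^2a\cdot\nabla^2b+\Ric_\Phi(\nabla a,\nabla b),$$
where $\Ric_\Phi=\Ric+\nabla^2\Phi$.

\begin{lemma}\label{three}
We have $L(1)\delta a=i\se\,\cL a$ and
\begin{align}
&Y(\delta a,1)^*=Y(\delta a,1)+i\se\,Y(\cL a,1),\label{adj}\\
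&x_{(0)}\delta a=-(\delta a)_{(0)}x=i\se\,\Gamma(a,x),\label{zero}\\
&(\delta a)_{(1)}\delta b=\Gamma(a,b)+\ep\,\Gamma_2(a,b),\label{pole}\\
&(\delta a)_{(-1)}x=x\cdot\delta a-\ep\,\delta\Gamma(a,x),\label{skew}\\
&\delta(ab)=a\cdot\delta b+b\cdot\delta a-\ep\,\delta\Gamma(a,b),\label{leib}\\
&\bra\delta a,Y(x,1)\delta b\ket=\bra x,\Gamma(a,b)+\ep\,\Theta(a,b)\ket,
\label{theta}\\
&\bra K_a,Y(x,1)K_b\ket=\bra x,\Gamma_2(a,b)\ket+O(\ep),\label{KK}\\
&\bra L(-2)x,Y(\delta a,1)\delta b\ket
=\bra x,\Gamma(a,b)-\tfrac32\ep\,\Gamma(\cL a,b)\ket+O(\ep^2).\label{ward}
\end{align}
\end{lemma}
\pf
The first formula follows from $[L(1),L(-1)]=2L(0)$. By (F2),
\begin{equation}\label{comm}
Y(\delta a,1)=i\ep^{-1/2}[L(0),Y(a,1)]-\tfrac i2\se\,Y(\cL a,1),
\end{equation}
which gives (\ref{adj}). Suppose that $a,b,x$ are eigenvectors of $L(0)$ with
eigenvalues $h_a,h_b,h_x$. Put $s=h_x-h_a-h_b$ and $C=\bra x,ab\ket$. Then
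$\bra x,Y(a,z)b\ket=C|z|^{2s}$, $\bra x,\Gamma(a,b)\ket=-sC/\ep$ and
$\bra x,\Gamma_2(a,b)\ket=s^2C/\ep^2$. Using (F2) we obtain (\ref{zero}) and
\begin{eqnarray*}
\bra x,Y(L(-1)a,1)L(-1)b\ket&=&s(1-s)\,C,\\
\bra L(-1)a,Y(x,1)L(-1)b\ket&=&((s+2h_a)(s+2h_b)-s)\,C,\\
\bra L(-2)x,Y(L(-1)a,1)L(-1)b\ket&=&s(1+s)(1-s-3h_a)\,C.
\end{eqnarray*}
For (\ref{KK}) the factor in the second line occurs twice. These identities
are polynomial in the weights. So they extend by multilinearity, with each
weight replaced by $\ep\cL/2$, and (L1) bounds the error terms. Finally
(\ref{skew}) follows from skew-symmetry and (\ref{zero}), and (\ref{leib})
follows from (\ref{skew}) and
$\delta(ab)=(\delta a)_{(-1)}b+a\cdot\delta b$.
\epfv

For vectors $\psi$ of unbounded energy, estimates such as $O(\se)$ refer to
the norms $\|r^{L(0)+\bL(0)}\psi\|$, $0<r<1$. For $u,\psi$ as in (L3), the
squares of these norms of $Y(u,1)\psi$ are four-point functions, and so
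are bounded. Hence the expansions in (F3) converge uniformly in $n$.

\section{The currents on the limit space and the Sugawara construction}

In this section, we show that two Heisenberg algebras act on $\cW$ and
account for the whole Virasoro action if $c_n\to\dim X$. Let $\cW_{p,q}$ be
the subspace on which $L(0)=p$ and $\bL(0)=q$. By unitarity, $L(-1)$
annihilates vectors with $L(0)=0$, and $L(1)$ annihilates vectors with
$L(0)=1$.

\begin{prop}\label{heis}
There are operators $J^\omega_k$, $\bJ^\omega_k$ on $\cW$, $\cA$-linear in
$\omega\in\Omega$ and commuting with $\cA$, such that
$\lim Y(\delta a,z)=\sum_kJ^{da}_kz^{-k-1}$ and
$$[J^\omega_k,J^{\omega'}_l]=k\,\delta_{k+l,0}\;\omega\cdot\omega',\qquad
[L(m),J^\omega_k]=-kJ^\omega_{k+m},\qquad[\bL(m),J^\omega_k]=0.$$
For real $\omega$, $(J^\omega_k)^*=J^\omega_{-k}$. The same holds with barred
and unbarred symbols exchanged. Moreover
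$[J^\omega_k,\bJ^{\omega'}_l]=0$ and $J^\omega_0=\bJ^\omega_0$.
\end{prop}
\pf
We have $L(-1)a=-i\se\,\delta a$, $\bL(-1)a=-i\se\,\bd a$ and
$\bL(-1)\delta a=-i\se K_a$. So by (F2) and (L3), the limit of $Y(a,z)$ is
independent of $z$ and commutes with both Virasoro algebras. The limit of
$Y(\delta a,z)$ is holomorphic, commutes with $\bL(m)$ and is primary of
weight one for $L(m)$. Its component $J^{da}_k$ of spin $-k$ therefore
lowers $L(0)$ by $k$ and preserves $\cW$. The adjoint is given by
(\ref{adj}). The components of spin $0$ of $Y(\delta a,1)$ and $Y(\bd a,1)$
are equal by (\ref{comm}), so $J_0^{da}=\bJ_0^{da}$.

Consider the limits of the functions
$\bra\nu,\mathbf{m}(u,z;\delta b,w;\psi,0)\ket$. For $u=a$ the limit is
independent of $z$, so $\cA$ commutes with $J^{db}_l$. For $u=\bd a$ it is
holomorphic in the coordinates $(\bar z,w)$ away from the diagonal. The
diagonal is totally real in these coordinates, and so is removable by
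Hartogs' continuity theorem. Hence $[\bJ^{da}_k,J^{db}_l]=0$. For
$u=\delta a$ the limit is holomorphic, and (L4) and the residue theorem give
$$[J^{da}_k,J^{db}_l]=k\,\delta_{k+l,0}\,\nabla a\cdot\nabla b
+[J^{da}_0,J^{db}_{k+l}].$$
The last term vanishes because $J^{da}_0=\bJ^{da}_0$.

It remains to show that $J_k=\sum x_jJ^{da_j}_k$ vanishes when
$\sum x_j\,da_j=0$. For $k>0$, the operator $J_k$ is locally nilpotent and
commutes with its adjoint $J_{-k}$, so both vanish. Then
$J_0=[L(1),J_{-1}]=0$.
\epfv

We abbreviate $J^{da}$ to $J^a$ and $J^{\omega_i}$ to $J^i$. For
$v\in\cS_p$ with limit in $\cW_{p,0}$, formula (\ref{comm}) gives
\begin{equation}\label{raise}
\lim\ep^{-1/2}\,\Pi_{p+1,0}Y(a,1)v=-iJ^a_{-1}v.
\end{equation}
{\it From now on we assume that $\lim c_n=N=\dim X$.}

\begin{prop}\label{sug}
Let $Z=\frac12\sum_i(J^i_0)^2$. On $\cW$ we have
$$L(0)=Z+\sum_i\sum_{k>0}J^i_{-k}J^i_k,\qquad
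\bL(0)=Z+\sum_i\sum_{k>0}\bJ^i_{-k}\bJ^i_k.$$
\end{prop}
\pf
Since $\sum_i(\omega\cdot\omega_i)\omega_i=\omega$, the operators
$S(m)=\frac12\sum_{i,k}:J^i_kJ^i_{m-k}:$ satisfy
$[S(m),J^\omega_k]=-kJ^\omega_{k+m}$. They form a Virasoro algebra of
central charge $N$. So the $L'(m)=L(m)-S(m)$ form a unitary representation
of central charge $0$. We now follow \cite{G}. Let $\psi\in\cW$,
$h_j=\bra\psi,L'(0)^j\psi\ket$, and let $m$ be so large that
$L'(m)\psi=L'(2m)\psi=0$. The Schwarz inequality for $L'(-2m)\psi$ and
$L'(-m)^2\psi$ reads
$$(6m^2h_1)^2\le4mh_1\,(8m^2h_2+4m^3h_1).$$
Letting $m\to\infty$ gives $h_1=0$. Thus $L'(0)=0$. The second formula is
proved in the same way.
\epfv

\begin{cor}\label{complete}
{\rm (a)} The operators $J^\omega_0$ vanish on $\cW_{p,0}$ and $\cW_{0,q}$.

{\rm (b)} For $\psi\in\cW_{1,0}$ we have $\psi=\sum J^i_{-1}J^i_1\psi$, and
similarly for $\cW_{0,1}$.

{\rm (c)} If $\psi\in\cW_{2,0}$ is annihilated by $L(1)$ and all $J^a_1$,
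then $\psi=0$.

{\rm (d)} On $\cW_{1,1}$, $Z$ is a projection and
$1-Z=\sum J^i_{-1}\bJ^j_{-1}\bJ^j_1J^i_1$.
\end{cor}
\pf
All the terms in Proposition \ref{sug} are nonnegative. This gives (a) and
(b). It also gives (c), since $J^a_2=[J^a_1,L(1)]$. On $\cW_{1,1}$, the operators
$\sum J^i_{-1}J^i_1$ and $\sum\bJ^j_{-1}\bJ^j_1$ are projections, and both
equal $1-Z$. This gives (d).
\epfv

\section{The three-form and the Ricci tensor}

In this section, we decompose the vectors $K_a\in\cW_{1,1}$. By
skew-symmetry, the limit of $Y(K_a,1)\delta b$ is a sum of vectors in the
spaces $\cW_{p,q}$ with $q\ge1$, and
\begin{equation}\label{Kexp}
\Pi_{0,1}Y(K_a,1)\delta b\to J^b_1K_a,\qquad
\Pi_{1,1}Y(K_a,1)\delta b\to-J^b_0K_a.
\end{equation}
Let $s$ denote the operation taking $a\cdot\delta b$ to
$\frac\ep2(\cL(a\cdot\delta b)-\cL a\cdot\delta b-a\cdot\delta\cL b)$. As in
Lemma \ref{three},
$$(\delta a)_{(0)}\delta b=i\ep^{-1/2}s\,(a\cdot\delta b),\qquad
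\Pi_{1,0}Y(\bd a,1)K_b=\ep^{-1}(s^2-s)(a\cdot\delta b).$$
By (L1), the second vector is in $\cS_1$, and
\begin{equation}\label{simple}
\ep^{-1/2}(\delta a)_{(0)}\delta b\in\cS_1,\qquad
\lim\ep^{-1/2}(\delta a)_{(0)}\delta b=-i\bJ^a_1K_b.
\end{equation}
Hence $t_a(\omega,\omega')=J^\omega_1\bJ^{\omega'}_1K_a$ lies in $\cA$, and
it defines a smooth tensor $t_a$. This tensor is real by (F4).

\begin{prop}\label{Hform}
There is a smooth real three-form $H$ such that
$t_a=\nabla^2a+\frac12H(\nabla a,\cdot,\cdot)$ and $d^*(e^{-\Phi}H)=0$. The
tensor $\tau=\Ric_\Phi-\frac14H^2$ is nonnegative, and
\begin{equation}\label{tau}
\bra ZK_a,xZK_b\ket=\int x\,\tau(\nabla a,\nabla b).
\end{equation}
\end{prop}
\pf
Apply $\bd$ to (\ref{pole}) and use (\ref{Kexp}). This gives
$J^b_1K_a+J^a_1K_b=\bd\,\Gamma(a,b)$ in $\cW$. Applying $\bJ^x_1$, we get the
first of the identities
\begin{eqnarray*}
t_a(\nabla b,\nabla x)+t_b(\nabla a,\nabla x)
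&=&\nabla x\cdot\nabla(\nabla a\cdot\nabla b),\\
t_a(\nabla x,\nabla b)+t_b(\nabla x,\nabla a)
&=&\nabla x\cdot\nabla(\nabla a\cdot\nabla b).
\end{eqnarray*}
The second follows by exchanging barred and unbarred symbols. The Hessians
satisfy the same identities. So $(t_a-\nabla^2a)(\nabla b,\nabla x)$ is
alternating in $a,b,x$. Being tensorial in $b$, it defines a three-form
$\frac12H$.

By Corollary \ref{complete}(d),
$\bra(1-Z)K_a,x(1-Z)K_b\ket=\int x\,t_a\cdot t_b$. Subtracting this from
(\ref{KK}) and using Bochner's formula, we obtain (\ref{tau}). Taking $a=b$
and $x=y^2$ shows that $\tau\ge0$.

Finally $\bra K_a,\bd(x\cdot\delta b)\ket=\bra\delta\cL a,x\cdot\delta b\ket$,
and $\bd(x\cdot\delta b)$ tends to $\bJ^x_{-1}\delta b+xK_b$. Hence
$$\int t_a(\nabla b,\nabla x)+\bra K_a,xK_b\ket
=\int x\,\nabla\cL a\cdot\nabla b.$$
Exchanging barred and unbarred symbols gives the same identity with
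$t_a(\nabla x,\nabla b)$. So $\int H(\nabla a,\nabla b,\nabla x)=0$. Thus
$H$ is orthogonal in $L^2(\mu)$ to all exact three-forms.
\epfv

By Corollary \ref{complete}(b), the vectors $J^a_1K_b$ and $\bJ^a_1K_b$ are
obtained by applying $\bJ^{P_{ab}}_{-1}$ and $J^{\bar P_{ab}}_{-1}$ to
$\one$, where
\begin{eqnarray*}
P_{ab}&=&t_b(\nabla a,\cdot)\;=\;\nabla^2b(\nabla a,\cdot)
-\tfrac12H(\nabla a,\nabla b,\cdot),\\
\bar P_{ab}&=&t_b(\cdot,\nabla a)\;=\;\nabla^2b(\nabla a,\cdot)
+\tfrac12H(\nabla a,\nabla b,\cdot).
\end{eqnarray*}

\begin{lemma}\label{tach}
We have $J^a_0K_b=J^b_0K_a$. If
$\sum\sigma_\alpha\,df_\alpha\otimes df_\alpha=\chi g$ with real
$f_\alpha,\chi\in\cA$ and signs $\sigma_\alpha$, then
$\|\sum\sigma_\alpha J^{f_\alpha}_0K_{f_\alpha}\|^2=2\int\chi^2\,\tr\tau$.
\end{lemma}
\pf
By (\ref{simple}), $\bd((\delta a)_{(0)}\delta b)\to0$. By (\ref{Kexp}), its
limit is $J^a_0K_b-J^b_0K_a$. By (\ref{tau}), the map $da\mapsto ZK_a$
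extends $\cA$-linearly to $\Omega$. Let $K^i$ be the image of $\omega_i$.
The operators $J^\omega_0$ vanish on the kernel of $Z$, so
$J^i_0K^j=J^j_0K^i$, and the vector in question is $\chi\sum J^i_0K^i$. The
$J^i_0$ are commuting Hermitian operators. So its squared norm is
$$\sum_{i,j}\bra J^j_0K^i,\chi^2J^i_0K^j\ket
=\sum_{i,j}\|\chi J^j_0K^i\|^2=2\sum_i\|\chi K^i\|^2.$$
Now use (\ref{tau}).
\epfv

\section{The Jacobi identity to first order}

In this section, we determine how far the products $u_{(k)}v$ are from
satisfying the Jacobi identity. Call a state {\it regular} if it lies in
$\cS_0$ or in $\delta\cS_0$.

\begin{lemma}\label{small}
Let $u,v$ be regular and $\psi=Y(u,1)v$. The part of $\psi$ in the windows
with $q\ge1$ is $O(\se)$. Each $\psi_p=\Pi_{p,0}\psi$ satisfies
$\bL(0)\psi_p=o(\se)$ and $\bra\psi_p,\bL(0)\psi_p\ket=O(\ep)$.
\end{lemma}
\pf
By (F2), $\bL(0)\psi=-i\se\,Y(\bd u,1)v+O(\ep)$. This gives the first claim.
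It also gives the second, because by skew-symmetry the limit of
$Y(\bd u,1)v$ has $\bL(0)\ge1$. The third follows from
$\bL(-1)\psi=O(\se)$ and $\bL(1)\bL(-1)\ge2\bL(0)$.
\epfv

Let $u_1,u_2,u_3$ be regular, let $\nu\in\cT$ lie in a window $F^{p,0}$, and
let $\varphi$ be a rational function with poles only at $0,1,\infty$. Let
$\res_\infty$ denote the coefficient of $z^{-1}$ in an expansion at
infinity. Define
\begin{eqnarray*}
A_\infty&=&\res_\infty\,\varphi(z)\sum_{j,k}
\bra\nu,(u_3)_{(k)}(u_2)_{(j)}u_1\ket z^{-k-1},\\
A_0&=&\res_0\,\varphi(z)\sum_{j,k}
\bra\nu,(u_2)_{(j)}(u_3)_{(k)}u_1\ket z^{-k-1},\\
A_1&=&\res_1\,\varphi(z)\sum_{j,k}
\bra\nu,((u_3)_{(k)}u_2)_{(j)}u_1\ket(z-1)^{-k-1}.
\end{eqnarray*}
In a vertex algebra one has $A_\infty=A_0+A_1$.

\begin{thm}\label{jacobi}
{\rm (a)} We have $A_\infty-A_0-A_1=o(\se)$.

{\rm (b)} Suppose that $\nu$ is regular. Then the functions
\begin{eqnarray*}
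R_0(z)&=&-\bar z^2\lim\bra\nu,\mathbf{m}(\bd u_3,z;u_2,1;\bd u_1,0)\ket,\\
R_1(z)&=&-(\bar z-1)^2\lim\bra\nu,\mathbf{m}(\bd u_3,z;\bd u_2,1;u_1,0)\ket
\end{eqnarray*}
are holomorphic on $\mathbb{C}\setminus\{0,1\}$, and
$\ep^{-1}(A_\infty-A_0-A_1)$ tends to
$$\res_\infty\,\varphi R_1\log(1-z^{-1})-\res_0\,\varphi R_1\log(1-z)
-\res_1\,\varphi R_0\log z.$$
\end{thm}
\pf
Put $\Psi(z)=\bra\nu,\mathbf{m}(u_3,z;u_2,1;u_1,0)\ket$. For small $r$, let
$I_\infty(r)$, $I_0(r)$ and $I_1(r)$ be the integrals of
$\varphi\Psi\,dz/2\pi i$ over the circles $|z|=1/r$, $|z|=r$ and $|z-1|=r$.
Near these circles, $\Psi$ has the expansions
$$\bra\nu,Y(u_3,z)Y(u_2,1)u_1\ket,\qquad\bra\nu,Y(u_2,1)Y(u_3,z)u_1\ket,$$
$$\bra e^{L(1)+\bL(1)}\nu,Y(u_1,-1)Y(u_3,z-1)u_2\ket.$$
Let $\zeta$ be $z^{-1}$, $z$ or $z-1$, respectively. By scaling covariance,
each expansion is an integral power of $\zeta$ times an expression
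$$\bra\psi',\zeta^{L(0)}\bar\zeta^{\bL(0)}\psi\ket.$$
Here $\psi=Y(u,1)v$ with $u,v$ regular, and $\psi'$ is a finite sum of
vectors $Y(u',\pm1)\nu'$ with $u'$ regular and $\nu'\in\cT$. If $\nu$ is
regular, so is each $\nu'$. The states $u,v,u',\nu'$ depend on $\zeta$ only
through factors $r^{\pm2\bL(0)}$. Integration over the circle retains spins
bounded above and turns the powers of $\zeta$ into $r^{2\bL(0)}$. If all
the factors $r^{\pm2\bL(0)}$ are deleted, the windows with $q=0$ contribute
exactly $A_\infty$, $A_0$ or $A_1$. (For $A_1$, use skew-symmetry.)

(a) The limit of $\ep^{-1/2}\partial_{\bar z}\Psi$ is zero. To see this,
expand it with $\bd u_3$ as the innermost vector. This vector has $\bL(0)=1$
in the limit, the other two vertex operators commute with $\bL(0)$, and
$\nu$ has $\bL(0)\le\frac12$. So by Stokes' theorem,
$I_\infty=I_0+I_1+o(\se)$ for fixed $r$.

By Lemma \ref{small}, the windows with $q\ge1$ contribute
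$O(r)\se$ to each integral. In the windows with $q=0$, deleting the factors
$r^{\pm2\bL(0)}$ costs $o(\se)$. This is clear from (L1) and
Lemma \ref{small}, except for the factor acting on $\nu$ in $I_\infty$.
That factor can be moved onto $\eta=(u_3)_{(k)}(u_2)_{(j)}u_1$. For every
$\nu$, the limit of $\ep^{-1/2}\bra\nu,\bL(0)\eta\ket$ is a multiple of a
Fourier coefficient of $\lim\ep^{-1/2}\partial_{\bar z}\Psi=0$. So
$\bL(0)\eta=o(\se)$, as required. Now let $r\to0$.

(b) Let $G=\bra\nu,\mathbf{m}(u_3,z_3;u_2,z_2;u_1,z_1)\ket$ and
$\bar\partial_j=\partial/\partial\bar z_j$. We have $\bL(1)\nu=0$, and
$\bL(0)=\ep\cL/2$ on regular states. So translation and scaling
covariance, applied to $\bar\partial_3G=O(\se)$, give
$$\bar\partial_3G=\sum_{j=1,2}(\bar z_3-\bar z_j)\,
\bar\partial_j\bar\partial_3G+O(\ep^{3/2}).$$
By (L3), $\ep^{-1}\bar\partial_j\bar\partial_3G$ has a limit which is
holomorphic in the remaining variable. By the same covariance, this limit is
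$(\bar z_3-\bar z_j)^{-2}$ times a holomorphic function. Therefore $R_0$ and
$R_1$ are holomorphic, and
$\ep^{-1}\partial_{\bar z}\Psi\to R_0/\bar z+R_1/(\bar z-1)$. Thus Stokes'
theorem applies, with error $o(\ep)$, to the function
$$\varphi\,(\Psi-\ep R_0\log|z|^2-\ep R_1\log|z-1|^2).$$

Lemma \ref{small} now applies to both $\psi$ and $\psi'$. So the windows
with $q\ge1$ contribute $O(r)\ep$. In the windows with $q=0$, each factor
$r^{\pm2\bL(0)}$ can be replaced by $1\pm2\bL(0)\log r$ with error
$o(\ep)$, and the terms in $\log r$ are $O(\ep)$. Hence for
$\lambda=\infty,0,1$,
$$\lim_n\ep^{-1}(I_\lambda(r)-A_\lambda)=B_\lambda\log r+O(r)$$
with constants $B_\lambda$. The integrals of
$\varphi(R_0\log|z|^2+R_1\log|z-1|^2)\,dz/2\pi i$ over the three circles are,
up to multiples of $\log r$ and terms $O(r)$, the three residues in the
statement. Comparing constant terms as $r\to0$ proves (b).
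\epfv

\begin{cor}\label{first}
Put $w_{ab}=(\delta a)_{(-1)}\delta b$. Up to errors of norm $o(\se)$,
\begin{align}
(\delta a')_{(1)}(x\cdot\delta a)&=x\,\Gamma(a',a),\label{f1}\\
(\delta a')_{(1)}w_{ab}&=\Gamma(a',b)\cdot\delta a+\Gamma(a',a)\cdot\delta b,
\label{f2}\\
(\delta a')_{(1)}L(-2)x&=x\cdot\delta a',\label{f3}\\
L(1)w_{ab}&=i\se\,(\cL b\cdot\delta a+\cL a\cdot\delta b)
+(\delta a)_{(0)}\delta b.\label{f4}
\end{align}
\end{cor}
\pf
For the first two, use Theorem \ref{jacobi}(a) with $\varphi=z$ and
$u_3=\delta a'$, taking for $\nu$ the normalized error. Then apply
(\ref{pole}) and (\ref{skew}). In (\ref{f1}) the remaining term is
$((\delta a')_{(0)}x)_{(0)}\delta a$, which is $O(\ep)$ by (\ref{zero}). In
(\ref{f2}) it is $v_{(0)}\delta b$ with $v=(\delta a')_{(0)}\delta a$. By
skew-symmetry,
\begin{equation}\label{sk2}
v_{(0)}\delta b=-(\delta b)_{(0)}v+L(-1)(\delta b)_{(1)}v.
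\end{equation}
This is $o(\se)$ by (\ref{simple}) and Corollary \ref{complete}(a). The last
two formulas follow from the commutator formula (F2) with $m=-2$ and
$m=1$, together with (\ref{skew}) and (\ref{raise}).
\epfv

Let $\mathcal{R}$ be the space of real elements of $\cS_0$, modulo those $x$
for which $\bra x,y\ket=o(\ep)$ for all $y$. Such an $x$ has norm $o(\se)$.
By the symmetry of $\bra x,ab\ket$ and of $\cL$, the product, $\cL$ and
$\Gamma$ descend to $\mathcal{R}$. For formal sums
$\omega=\sum y_j\,da_j$ and $\omega'=\sum x_k\,db_k$ with entries in
$\cS_0$, put
$$\iota\omega=\sum y_j\cdot\delta a_j\in\cS_1,\qquad
(\omega',\omega)=\sum(x_ky_j)\Gamma(b_k,a_j)\in\mathcal{R}.$$
Call $\omega$ {\it null} if it defines the zero one-form on $X$.

\begin{prop}\label{ring}
The algebra $\mathcal{R}$ is commutative and associative, and $\Gamma$ is a
derivation of $\mathcal{R}$ in each variable. If $\omega$ and $\omega'$ are
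null, then
$\bra\iota\omega',\iota\omega\ket=\bra\one,(\omega',\omega)\ket+o(\ep)$.
\end{prop}
\pf
We use Theorem \ref{jacobi}(b) twice, with $u_3=x$ and $u_2=y$. Since
$\lim Y(\bd x,z)$ is antiholomorphic, $R_0$ and $R_1$ are constants. For
$\varphi=1/(z(z-1))$ and $\varphi=1/(z-1)$ all three residues then vanish.
The first choice, with $u_1=a$ and $\nu=b$, gives
$\bra b,(xy)a\ket=\bra b,y(xa)\ket+o(\ep)$. This is associativity. The second,
with $u_1=\delta a$ and $\nu=\delta b$, gives by (\ref{zero}) and
(\ref{theta})
\begin{multline*}
\bra x\cdot\delta b,y\cdot\delta a\ket=\bra xy,\Gamma(a,b)\ket\\
+\ep\int\big(xy\,\Theta(a,b)-\Gamma(x,b)\Gamma(y,a)
-\Gamma(x,a)\Gamma(y,b)\big)+o(\ep).
\end{multline*}

Sum this over the terms of a null $\omega=\sum y_j\,da_j$. The tensor
$S=\sum y_j\nabla^2a_j=-\sum dy_j\otimes da_j$ is symmetric, and
$\sum y_j\cL a_j=\sum\Gamma(y_j,a_j)=-\tr S$. The integral becomes
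\begin{multline*}
\int\Big(xS\cdot\nabla^2b+S(\nabla x,\nabla b)
+x\nabla b\cdot\big(\nabla\tr S+\sum\cL a_j\nabla y_j\big)\\
+(\nabla x\cdot\nabla b-x\cL b)\,\tr S\Big).
\end{multline*}
The terms containing $\tr S$ cancel after integration by parts. Integrating
the first two terms by parts, we find that for null $\omega$ and
arbitrary $\omega'$,
\begin{equation}\label{null}
\bra\iota\omega',\iota\omega\ket=\bra\one,(\omega',\omega)\ket
+\ep\int\sum_j\nabla^2y_j(\nabla a_j,\omega')+o(\ep).
\end{equation}
This proves the last claim. Now take $\omega=d(ab)-a\,db-b\,da$. The integral
in (\ref{null}) equals $-\int\omega'\cdot d\Gamma(a,b)$, and by (\ref{leib})
the left-hand side is $\ep$ times the same number, up to $o(\ep)$. So
$\bra\one,(\omega',\omega)\ket=o(\ep)$ for all $\omega'$. This is the Leibniz
rule.
\epfv

\begin{prop}\label{gram}
The limit of
$$\ep^{-1}\big(\bra w_{a'b'},w_{ab}\ket-\bra\Gamma(a,b'),\Gamma(b,a')\ket
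-\bra\Gamma(a,a'),\Gamma(b,b')\ket\big)$$
is $\bra J^{b'}_0K_{a'},J^b_0K_a\ket+\int(E_1+E_2)$, where
\begin{eqnarray*}
E_1&=&\Gamma(a,b')\,\big(\Gamma_2(b,a')-\Gamma(b,\cL a')\big)
+\Gamma(b,a')\,\big(\Gamma_2(a,b')-\Gamma(\cL a,b')\big)\\
&&+\,\Gamma(b,b')\,\big(\Gamma_2(a,a')-\Gamma(a,\cL a')\big)
+\Gamma(a,a')\,\Theta(b,b'),\\
E_2&=&\cL b\;t_a(\nabla b',\nabla a')-\cL b'\;t_a(\nabla b,\nabla a')\\
&&-\,\bar P_{bb'}\cdot\bar P_{a'a}+P_{b'b}\cdot P_{aa'}
+\tfrac12P_{b'a'}\cdot P_{ba}.
\end{eqnarray*}
\end{prop}
\pf
Apply Theorem \ref{jacobi}(b) with $\varphi=z$ and
$(\nu,u_3,u_2,u_1)=(\delta b',\delta a',\delta a,\delta b)$. By (\ref{adj}) and
(\ref{raise}),
$A_\infty=\bra w_{a'b'}+\ep\,w_{\cL a',b'},w_{ab}\ket+o(\ep)$. By Proposition
\ref{heis},
$$\bra w_{\cL a',b'},w_{ab}\ket\to
\int\big(\Gamma(a,\cL a')\Gamma(b,b')+\Gamma(b,\cL a')\Gamma(a,b')\big).$$
By (\ref{adj}), (\ref{zero}) and (\ref{pole}),
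$$A_0=\bra\Gamma(a,b')+\ep\Gamma_2(a,b')-\ep\Gamma(\cL a,b'),\;
\Gamma(b,a')+\ep\Gamma_2(b,a')\ket.$$
The term $k=1$ of $A_1$ is, by (\ref{pole}) and (\ref{theta}),
$$\bra\Gamma(a,a')+\ep\Gamma_2(a,a'),\;\Gamma(b,b')+\ep\Theta(b,b')\ket.$$
These account for $E_1$. The term $k=0$ of $A_1$ is
$\bra\delta b',v_{(0)}\delta b\ket$ with $v=(\delta a')_{(0)}\delta a$. By
(\ref{sk2}) and (\ref{adj}), it equals
$$\bra-(\delta b)_{(0)}\delta b'-i\se\,\cL b\cdot\delta b'
+i\se\,\cL b'\cdot\delta b,\;v\ket+o(\ep).$$
By (\ref{simple}), this gives the first three terms of $E_2$.

It remains to compute the residues. The limit of $Y(K_a,1)$ is Hermitian by
(\ref{comm}). Expanding $R_1$ at infinity and using (\ref{Kexp}), we get
$$R_1(z)=-\int P_{b'a'}\cdot P_{ba}
-\bra J^{b'}_0K_{a'},J^b_0K_a\ket\,z^{-1}+O(z^{-2}).$$
So the residue at infinity is
$\frac12\int P_{b'a'}\cdot P_{ba}+\bra J^{b'}_0K_{a'},J^b_0K_a\ket$. The pole of
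$R_1$ at $0$ is at most double, so the residue at $0$ vanishes. At $1$,
(\ref{Kexp}) gives
$$R_0(z)=-\bra J^{b'}_1K_b,J^a_1K_{a'}\ket\,(z-1)^{-2}+O((z-1)^{-1}).$$
So $-\res_1\,zR_0\log z=\int P_{b'b}\cdot P_{aa'}$.
\epfv

\begin{prop}\label{closed}
The form $H$ is closed.
\end{prop}
\pf
Let $\Alt$ denote the signed average over the permutations of
$(a,b,a',b')$. Put
$$A=\Alt\!\int P_{ab}\cdot P_{a'b'},\qquad
\bar A=\Alt\!\int\bar P_{ab}\cdot\bar P_{a'b'},$$
$$B=\Alt\!\int\cL a\,H(\nabla b,\nabla a',\nabla b').$$
By skew-symmetry,
$w_{ab}-w_{ba}=\frac12L(-1)((\delta a)_{(0)}\delta b-(\delta b)_{(0)}\delta a)$.
So $\ep^{-1}\Alt\bra w_{a'b'},w_{ab}\ket\to\frac12\bar A$ by (\ref{simple}).
In Proposition \ref{gram}, only $E_2$ survives $\Alt$, and it gives
$B-\bar A+\frac32A$. Hence $\bar A-A=\frac23B$. On the other hand, the formulas
for $P$ and $\bar P$ give
$\bar A-A=\Alt\int H([\nabla a,\nabla b],\nabla a',\nabla b')$. By Cartan's
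formula and integration by parts,
$$\int dH(\nabla a,\nabla b,\nabla a',\nabla b')=4B-6(\bar A-A)=0.$$
So $dH$ is orthogonal in $L^2(\mu)$ to all exact four-forms, and in
particular to itself.
\epfv

\section{The stress tensor as a quadratic expression in the currents}

In this section, we approximate $L(-2)\chi$, for suitable $\chi\in\cS_0$, to
within $o(\se)$. Since we assume no rate of convergence, the inverse of the
metric has to be constructed in $\mathcal{R}$ and not merely in $\cA$. For
this we need to know that $\Gamma$ has rank $N$ over $\mathcal{R}$.

Fix a finite set $\mathcal{E}\subset\cS_0$ of real elements whose
differentials generate the $\cA$-module $\Omega$. For an $N$-tuple
$I=(e_1,\dots,e_N)$ in $\mathcal{E}$, let $D_I$ and $(M_I^{jk})$ be the
determinant and the adjugate of the matrix $(\Gamma(e_j,e_k))$. Products of
several factors are formed in $\cS_0$ with some fixed bracketing.

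\begin{lemma}\label{rank}
In $\mathcal{R}$ we have
$D_I^2\,\Gamma(a,b)=D_I\sum_{j,k}M^{jk}_I\,\Gamma(a,e_j)\,\Gamma(b,e_k)$.
\end{lemma}
\pf
Fix $y,a_0,\dots,a_N\in\cS_0$. For $B=(b_1,\dots,b_N)\in\mathcal{E}^N$, let
$\eta_B$ be the formal sum obtained by multiplying by $y$ the determinant
whose first row is $(da_0,\dots,da_N)$ and whose other rows are
$(\Gamma(b_j,a_0),\dots,\Gamma(b_j,a_N))$. We claim that
$m=\max_B\|\iota\eta_B\|$ is $o(\se)$.

If not, the vectors $\psi_B=\lim m^{-1}\iota\eta_B$ lie in $\cW_{1,0}$ and
are not all zero. By (\ref{f1}),
$$J^{b_0}_1\psi_{(b_1,\dots,b_N)}=\lim m^{-1}\,y\det(\Gamma(b_j,a_k))_{j,k=0}^N.$$
This is alternating in $b_0,\dots,b_N\in\mathcal{E}$. It is $\cA$-linear in
$db_0$, and hence in each $db_j$. So it defines an alternating
$(N+1)$-linear map on $\Omega$. Such a map is zero, because $\Omega$ is the
image of the projection matrix $(\omega_i\cdot\omega_j)$, which has rank $N$.
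Corollary \ref{complete}(b) then gives $\psi_B=0$, a contradiction.

Taking $B=I$ and $(a_0,\dots,a_N)=(a,I)$, we see that
$$\eta(a)=D_I\,da-\sum M^{jk}_I\,\Gamma(a,e_j)\,de_k$$
is null and that $\iota(y\eta(a))=o(\se)$ for all $y$. By Proposition
\ref{ring}, $(\eta(a),\eta(b))=0$ in $\mathcal{R}$. Since $(\eta(a),de_k)=0$ for
all $k$, this says that $D_I\,(\eta(a),db)=0$.
\epfv

The function $\sum_ID_I^2$ is positive on $X$. So as $y$ varies, the elements
$\chi=y\sum_ID_I^2$ are dense among the real smooth functions. Fix one of
them, and consider the formal symmetric tensor
$y\sum_ID_I\sum M_I^{jk}\,de_j\,de_k$. Using
$$2x\,da\,db=d(xa)\,db+d(xb)\,da-dx\,d(ab)$$
and polarization, write it as $\sum\sigma_\alpha\,(df_\alpha)^2$ with real
$f_\alpha\in\cS_0$ and $\sigma_\alpha=\pm1$. Proposition \ref{ring} and Lemma
\ref{rank} give, in $\mathcal{R}$,
\begin{equation}\label{iso}
\sum\sigma_\alpha\Gamma(f_\alpha,a)\Gamma(f_\alpha,b)=\chi\,\Gamma(a,b),\qquad
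\sum\sigma_\alpha\Gamma(f_\alpha,f_\alpha)=N\chi.
\end{equation}
Put
$$w=\sum\sigma_\alpha w_{f_\alpha f_\alpha},\qquad W=w-2L(-2)\chi.$$

\begin{prop}\label{stress}
We have $W=\frac12L(-1)L(1)W+o(\se)$, and
$\|W\|^2=\frac12\|L(1)W\|^2+o(\ep)$.
\end{prop}
\pf
By (\ref{f2}) and (\ref{f3}), $(\delta a)_{(1)}W=2\iota\omega+o(\se)$, where
$\omega=\sum\sigma_\alpha\Gamma(a,f_\alpha)\,df_\alpha-\chi\,da$. By
(\ref{iso}), $\omega$ is null and $(\omega,\omega)=0$. So
$(\delta a)_{(1)}W=o(\se)$ by Proposition \ref{ring}. Also $\bL(0)W=o(\se)$ by
Lemma \ref{small}.

By (\ref{f4}) and (\ref{simple}), $\ep^{-1/2}L(1)W$ has a limit
$v\in\cW_{1,0}$. We have $L(1)L(-1)v=2v$, and $J^a_1L(-1)v=J^a_0v=0$ by
Corollary \ref{complete}(a). So the images of $W'=W-\frac12L(-1)L(1)W$ under
$L(1)$, $\bL(0)$ and $(\delta a)_{(1)}$ are all $o(\se)$. If $W'$ were not
$o(\se)$, the limit of $W'/\|W'\|$ would contradict Corollary
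\ref{complete}(c). The second claim follows from $\|L(-1)v\|^2=2\|v\|^2$.
\epfv

\section{The Einstein equations}

In this section, we prove the main theorem by computing both sides of the
second formula in Proposition \ref{stress}.

\begin{thm}\label{main}
Let $(X,g,\Phi)$ be a large volume limit of a sequence of unitary conformal
field theories whose central charges $c_n$ tend to $N=\dim X$. Then
$$\kappa=\lim\frac{N-c_n}{\ep_n}$$
is finite, and there are a smooth three-form $H$ and a smooth symmetric tensor
$\tau\ge0$ on $X$ such that
$$\Ric+\nabla^2\Phi=\tfrac14H^2+\tau,\qquad dH=0,\qquad d^*(e^{-\Phi}H)=0,$$
$$R+2\Delta\Phi-|\nabla\Phi|^2-\tfrac1{12}|H|^2=\tfrac13\kappa.$$
If in addition $\cL\,\Pi_{1,1}Y(a,1)K_b$ is bounded for all $a,b\in\cS_0$,
then $\tau=0$.
\end{thm}
\pf
The first three equations are Propositions \ref{Hform} and \ref{closed}. The
additional condition gives $J^a_0K_b=0$ by (\ref{comm}). Then $ZK_b=0$, and
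$\tau=0$ by (\ref{tau}). We turn to the last equation.

On $X$ we have $\sum\sigma_\alpha\,df_\alpha\otimes df_\alpha=\chi g$. Put
$\xi=d\chi$. Differentiating, we see that the tensor
$C=\sum\sigma_\alpha\nabla^2f_\alpha\otimes df_\alpha$ is
$C_{ijk}=\frac12(\xi_ig_{jk}+\xi_jg_{ik}-\xi_kg_{ij})$. Put
$$\Lambda=\sum\sigma_\alpha(\cL f_\alpha)^2,\qquad
\Upsilon=\sum\sigma_\alpha\Gamma(\cL f_\alpha,f_\alpha),\qquad
\beta=\sum\sigma_\alpha\cL f_\alpha\,df_\alpha.$$
Taking traces of $C$ and integrating by parts, we get
\begin{equation}\label{beta}
\beta=(\tfrac N2-1)\xi+\chi\,d\Phi,\qquad
\int\chi\Upsilon=\int(\chi\Lambda-\xi\cdot\beta).
\end{equation}
We also have the following identities, in which $\Sigma$ denotes summation
with the signs $\sigma_\alpha$ over the indices that occur:
\begin{align*}
&\Sigma\,P_{f_\alpha f_\alpha}=\Sigma\,\bar P_{f_\alpha f_\alpha}=\tfrac N2\xi,\qquad
\Sigma\,\cL f_\alpha\,\Delta f_\alpha=-\Lambda+d\Phi\cdot\beta,\\
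&\Sigma\,\Gamma(f_\alpha,f_\gamma)\Gamma_2(f_\alpha,f_\gamma)
=|C|^2+\chi^2\tr\Ric_\Phi,\qquad|C|^2=\tfrac{3N-2}4|\xi|^2,\\
&\Sigma\,P_{f_\alpha f_\gamma}\cdot P_{f_\gamma f_\alpha}
=\Sigma\,\bar P_{f_\alpha f_\gamma}\cdot\bar P_{f_\gamma f_\alpha}.
\end{align*}
The last one holds because the two sides are exchanged by $H\mapsto-H$, and
the terms linear in $H$ are contractions of $H$ with $C$, which vanish.

Now use Proposition \ref{gram} with $a=b=f_\alpha$ and $a'=b'=f_\gamma$. By
(\ref{iso}), the leading terms add up to $2N\|\chi\|^2+o(\ep)$. Together with
Lemma \ref{tach}, this gives
\begin{multline*}
\|w\|^2=2N\|\chi\|^2+\ep\int\Big((3N-2)|\xi|^2+4\chi^2\tr\Ric_\Phi
-5\chi\Upsilon+|\beta|^2\\
-\chi\Lambda+\chi\,d\Phi\cdot\beta-\tfrac N2\xi\cdot\beta
+\tfrac{N^2}8|\xi|^2+2\chi^2\tr\tau\Big)+o(\ep).
\end{multline*}
By (\ref{ward}), (\ref{iso}), (\ref{f4}), (\ref{simple}) and the Virasoro
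relations, we have, up to $o(\ep)$,
\begin{align*}
-4\bra L(-2)\chi,w\ket&=-4N\|\chi\|^2+6\ep\int\chi\Upsilon,\\
4\|L(-2)\chi\|^2&=2c_n\|\chi\|^2+8\ep\int|\xi|^2,\\
-\tfrac12\|L(1)W\|^2&=-\tfrac\ep2\int\big|2\beta+(6-\tfrac N2)\xi\big|^2.
\end{align*}
By Proposition \ref{stress}, the sum of these four expressions is $o(\ep)$.
Substitute (\ref{beta}) for $\int\chi\Upsilon$ and $\chi\,d\Phi$. The terms in
$\Lambda$ and $|\beta|^2$ cancel, and the terms containing $\xi$ reduce to
$$\int\big((6N-12)|\xi|^2-12\,\xi\cdot\beta\big)
=-12\int\chi\,d\chi\cdot d\Phi=6\int\chi^2(\Delta\Phi-|\nabla\Phi|^2).$$
Therefore $\kappa$ is finite, and
$$\kappa\int\chi^2=\int\chi^2\big(2\,\tr\Ric_\Phi+\tr\tau
+3\Delta\Phi-3|\nabla\Phi|^2\big).$$
Since the functions $\chi$ are dense,
\begin{equation}\label{final}
\kappa=2\,\tr\Ric_\Phi+\tr\tau+3(\Delta\Phi-|\nabla\Phi|^2)
\end{equation}
at every point of $X$. Now use $\tr\Ric_\Phi=R+\Delta\Phi$ and
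$\tr\tau=R+\Delta\Phi-\frac14|H|^2$.
\epfv

\begin{cor}\label{flat}
Under the hypotheses of Theorem \ref{main},
$$\kappa=\int_X\big(\tfrac12|H|^2+3\,\tr\tau\big)\,d\mu\ge0.$$
The metric $g$ is Ricci flat if and only if $c_n=N+o(\ep_n)$, and in that case
$\Phi$ is constant and $H=0$. In particular, if $c_n=\dim X$ for all $n$, then
$X$ is Ricci flat.
\end{cor}
\pf
Integrate (\ref{final}), using $\int(\Delta\Phi-|\nabla\Phi|^2)=0$ and
$\tr\Ric_\Phi=\frac14|H|^2+\tr\tau$. If $\kappa=0$, then $H$ and $\tau$
vanish, and (\ref{final}) says that $e^{-\Phi}$ is harmonic. So $\Phi$ is
constant and $\Ric=0$. Conversely, if $\Ric=0$, then $\nabla^2\Phi\ge0$. So
$\Phi$ is constant, $H$ and $\tau$ vanish, and $\kappa=0$.
\epfv

\begin{cor}
Under the hypotheses of Theorem \ref{main}, $\kappa/3$ is the lowest
eigenvalue of $-4\Delta+R-\frac1{12}|H|^2$. If $X$ carries no metric of
positive scalar curvature, for instance if it is a torus or a K3 surface, then
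$g$ is Ricci flat.
\end{cor}
\pf
By Theorem \ref{main}, the positive function $e^{-\Phi/2}$ is an eigenfunction
with eigenvalue $\kappa/3$. If $g$ is not Ricci flat, then $N\ge2$ and
$\kappa>0$, so $-4\Delta+R$ is positive definite. For $N\ge3$ the conformal
Laplacian is then positive definite, and for $N=2$ the Euler characteristic
is positive. In both cases there is a metric of positive scalar curvature.
\epfv

This eigenvalue is Perelman's functional \cite{P}, in the form with a
three-form which was introduced for the perturbative renormalization group
flow in \cite{OSW}. We end with two remarks on examples, which are not used in
the proofs.

\begin{rema}
{\rm For the diagonal Wess-Zumino-Witten models of a compact simple simply
connected group $G$ at level $k\to\infty$, take $\ep=1/(k+h^\vee)$. Let $\cT$
consist of the states lying in finitely many affine modules, chosen
independently of $k$. Let $\cS_p$ consist of those in the windows $F^{p,0}$.
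Then $\cA$ is the algebra of representative functions on $G$, and the
$\omega_i$ are the Maurer-Cartan forms. The affine Ward identities reduce
(L3) and (L4) to the usual large level limit of the four-point functions
of primary fields. Here $N-c=Nh^\vee\ep$, $R=Nh^\vee/2$ and $|H|^2=4R$, in
agreement with Theorem \ref{main}. Toroidal models of large radius are treated
in the same way, and have $\kappa=0$.}
\end{rema}

\begin{rema}
{\rm The diagonal minimal models, with $c=1-6/p(p+1)$, converge to an
interval with a dilaton \cite{RW}. For $\ep=1/2p(p+1)$ it is $[0,\pi]$, with
$e^{-\Phi}$ proportional to $\sin^2x$. Theorem \ref{main} does not cover this
case, since the interval has a boundary. Its equations nevertheless hold in
the interior, where $2\Phi''-(\Phi')^2=4=\kappa/3$ and
$\tau=2\sin^{-2}x\,dx^2$. So the matter term must be kept in any extension of
the theorem to singular targets.}
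\end{rema}

\begin{thebibliography}{CFMP}
\bibitem[P]{P} G. Perelman, The entropy formula for the Ricci flow and its
geometric applications, math/0211159.
\end{thebibliography}

\end{document}
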